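# Futorny's support conjecture for affine Lie algebras and superalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every simple weight module over an affine Kac–Moody algebra is either dense or parabolically induced, as conjectured by Futorny. No assumption is made on the level or on the dimensions of the weight spaces. We prove the same for all symmetrizable affine Lie superalgebras. For toroidal and extended affine Lie algebras there is exactly one further possibility: the support is an irrational half-space.

## 1. Introduction

We work over $\mathbb C$. Let $\mathfrak g$ be a Lie algebra or superalgebra with Cartan subalgebra $\mathfrak h$, set of nonzero roots $\Delta$, and root lattice $Q=\mathbb Z\Delta$. Let $V=\bigoplus_{\lambda\in\mathfrak h^*}V_\lambda$ be a simple weight module. Its weight spaces may be infinite-dimensional. Its support $S=\{\lambda:V_\lambda\ne0\}$ lies in one coset of $Q$, and $V$ is *dense* if $S$ is the whole coset.

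For a nonzero homomorphism $f:Q\to\mathbb Z$, put
$$\mathfrak l_f=\bigoplus_{f(\gamma)=0}\mathfrak g_\gamma,\qquad \mathfrak n_f=\bigoplus_{f(\gamma)>0}\mathfrak g_\gamma .$$
We call $V$ *(parabolically) induced* if some $\mathfrak n_f$ kills a nonzero vector. That vector can be taken of a single weight $\lambda$. The PBW theorem then gives $S\subset\lambda+\{f\le0\}$, so $V$ is not dense. Moreover, the top layer $\Omega=\bigoplus_{f(\gamma)=0}V_{\lambda+\gamma}$ is a simple $\mathfrak l_f$-module, and $V$ is the unique simple quotient of $U(\mathfrak g)\otimes_{U(\mathfrak l_f\oplus\mathfrak n_f)}\Omega$.

**Conjecture** (Futorny [F2]; see [B2, Conjecture 1] and [EF]). *A simple weight module over an affine Lie algebra is dense if and only if it is not parabolically induced.*

The conjecture allows induction from any proper parabolic subset of $\Delta$. Every such subset lies in a closed real half-space [DG, §1.3], so modules induced in this wider sense are also non-dense. It therefore suffices to prove that non-dense modules are induced in our sense.

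### Previous results

For finite-dimensional simple Lie algebras, the statement is the Fernando–Futorny theorem (see [Fe]), extended to arbitrary multiplicities in [DMP]. For affine Lie algebras it was known in the following cases:

- type $A_1^{(1)}$, by Futorny [F1];
- types $A_2^{(2)}$, $A_2^{(1)}$, $A_3^{(1)}$ and $A_4^{(1)}$, by Bunke [B1, B2], partly through an algorithmic case analysis;
- modules all of whose weight spaces are finite-dimensional, by Futorny–Tsylke [FT] at nonzero level and Dimitrov–Grantcharov [DG] at every level.

For affine Lie superalgebras, the parabolic induction theorems of Eswara Rao–Futorny [EF] and Yousofzadeh [Y1, Y2] assume finite-dimensional weight spaces. The recent characterization [Y3] assumes bounded multiplicities. For Witt algebras, Mazorchuk and Zhao [MZ] proved a support theorem without finiteness assumptions.

### New results

**Theorem A.** *Let $\mathfrak g$ be an affine Lie algebra or a symmetrizable affine Lie superalgebra, twisted or untwisted. Every simple weight $\mathfrak g$-module is either dense or induced. In particular, Futorny's conjecture holds.*

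**Theorem B.** *Let $\mathfrak g$ be an affine Lie algebra. Every simple weight $\mathfrak g$-module is the simple quotient of $U(\mathfrak g)\otimes_{U(\mathfrak p)}\Omega$, where $\mathfrak p=\mathfrak l\oplus\mathfrak n$ is a parabolic subalgebra, possibly $\mathfrak g$, and $\Omega$ is a simple weight $\mathfrak l$-module whose support is invariant under translation by all real roots of $\mathfrak l$.*

**Theorem C.** *Let $\mathfrak g$ be as in Theorem A. Let $V$ be a simple weight module that is not induced and has at least one nonzero finite-dimensional weight space. Then $V$ has level zero and all real root vectors act injectively. If $\mathfrak g$ is a Lie algebra, all weights of $V$ have the same finite multiplicity.*

So at nonzero level a single finite-dimensional weight space forces $V$ to be induced.

**Theorem D.** *Let $\mathfrak g$ be a toroidal Lie algebra or an extended affine Lie algebra of any nullity. A simple weight $\mathfrak g$-module is dense, or induced, or satisfies*
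$$\lambda_0+\{\gamma\in Q:f(\gamma)<a\}\ \subset\ S\ \subset\ \lambda_0+\{\gamma\in Q:f(\gamma)\le a\}$$
*for some $\lambda_0\in\mathfrak h^*$, some $a\in\mathbb R$, and a homomorphism $f:Q\to\mathbb R$ with dense image on the lattice spanned by the isotropic roots.*

### Method

We follow the strategy of Yousofzadeh [Y2]. One divides the real root vectors into injective and locally nilpotent ones, and chooses a functional that is nonpositive on the injective ones. One then finds a primitive vector by minimizing the set of positive roots that fail to kill a vector. Lemma 2 is a form of that minimization argument, and Section 5 also uses her treatment of isotropic odd roots.

In [Y2] and [DG], finite multiplicities ensure that a locally nilpotent root vector bounds the support in its direction. This fails in general. We replace it by a combinatorial observation. The support meets two adjacent lines in the imaginary direction in two sets, and *every translate of one is comparable with the other under inclusion*. Two nonempty proper subsets of $\mathbb Z$ with this property are half-lines.

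## 2. The setting and three lemmas

In the super case, all modules and subspaces are $\mathbb Z/2$-graded and all vectors are homogeneous. For $X\subset\mathfrak h^*$, write $\mathfrak g[X]=\bigoplus_{\gamma\in X}\mathfrak g_\gamma$ and $V[X]=\bigoplus_{\lambda\in X}V_\lambda$.

In Sections 2 and 3 we assume only that $\mathfrak h\subset\mathfrak g_{\bar0}$ acts diagonalizably on $\mathfrak g$, that $Q$ is finitely generated, and that there are a subgroup $K\subset Q$ and a nonempty set $\Phi\subset\Delta$ with the following properties.

**(H1)** $\Delta$ meets only finitely many cosets of $K$, and $\Phi=-\Phi=\Phi+K$.

**(H2)** For each $\beta\in\Phi$ there is an $\mathfrak{sl}_2$-triple $(E_\beta,h_\beta,F_\beta)$ in $\mathfrak g_{\bar 0}$, with $h_\beta\in\mathfrak h$ and $K(h_\beta)=0$. Either $E_\beta\in\mathfrak g_\beta$ and $F_\beta\in\mathfrak g_{-\beta}$, or $E_\beta\in[\mathfrak g_\beta,\mathfrak g_\beta]$ and $F_\beta\in[\mathfrak g_{-\beta},\mathfrak g_{-\beta}]$.

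The second option in (H2) is needed only for odd roots. In both cases $\beta(h_\beta)>0$, so $\beta$ has infinite order modulo $K$. Put $L=\mathbb Z\Phi$, and note that $K\subset L$.

The main example is an affine Lie algebra of type $X_N^{(r)}$, with $\Phi$ the set of real roots and $K=\mathbb Zr\delta$ [K2, Proposition 6.3]. There $L=Q$, because the simple roots are real.

Throughout, $V$ is a simple weight module with support $S$. Call a subspace $\mathfrak m\subset\mathfrak g$ *injective* if $\mathfrak mv\ne0$ for all nonzero $v\in V$. Call it *nil* if every $v\in V$ is killed by some power $\mathfrak m^n$. The first lemma extends Fernando's dichotomy from root vectors to subspaces, possibly infinite-dimensional.

**Lemma 1.** *(a) Let $\mathfrak a$ be a Lie superalgebra and $\mathfrak m$ a subspace with $(\operatorname{ad}\mathfrak m)^p\mathfrak a=0$ for some $p$. In any $\mathfrak a$-module, the vectors killed by a power of $\mathfrak m$ form a submodule.*

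*(b) If $\gamma\in Q$ has infinite order modulo $K$, every subspace $\mathfrak m\subset\mathfrak g[\gamma+K]$ is injective or nil.*

*Proof.* (a) If $\mathfrak m^nv=0$ and $x\in\mathfrak a$, the Leibniz rule gives
$$\mathfrak m^{n+p}xv\subset\sum_{j<p}\big((\operatorname{ad}\mathfrak m)^jx\big)\,\mathfrak m^{n+p-j}v=0 .$$

(b) By (H1), $(\operatorname{ad}\mathfrak m)^p\mathfrak g=0$ for large $p$. Apply (a) and the simplicity of $V$. ∎

**Lemma 2.** *Let $\mathfrak n=\mathfrak m_1+\dots+\mathfrak m_s+\mathfrak i$ be a Lie superalgebra, where $\mathfrak i$ is an ideal and*
$$[\mathfrak n,\mathfrak m_j]\subset\mathfrak m_{j+1}+\dots+\mathfrak m_s+\mathfrak i\qquad(1\le j\le s).$$
*Suppose a nonzero vector $v$ of an $\mathfrak n$-module is killed by $\mathfrak i$ and by a power of each $\mathfrak m_j$. Then $\mathfrak n$ kills a nonzero vector of $U(\mathfrak n)v$.*

*Proof.* The nilpotent superalgebra $\mathfrak n/\mathfrak i$ acts on $M=U(\mathfrak n)v$. By Lemma 1(a), every vector of $M$ is killed by a power of each $\mathfrak m_j$.

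For $0\ne w\in M$, let $j(w)$ be the largest $j$ with $\mathfrak m_jw\ne0$, or $0$ if there is none. Choose $w$ with $j=j(w)$ minimal, and suppose $j>0$. Take $n$ maximal with $\mathfrak m_j^nw\neq0$, and let $0\ne w'\in\mathfrak m_j^nw$. Then $\mathfrak m_jw'=0$. The ideal $\mathfrak m_{j+1}+\dots+\mathfrak m_s+\mathfrak i$ kills $w$, so it kills $w'$. Hence $j(w')<j$, a contradiction. ∎

**Lemma 3.** *Let $\beta\in\Phi$ and $\lambda,\mu\in S$, with $\lambda+\beta\notin S$ and $\mu-\beta\notin S$. Then $E_\beta$ and $F_\beta$ are locally nilpotent on $V$, and $\lambda(h_\beta)\in\mathbb Z_{\ge0}$ and $\mu(h_\beta)\in\mathbb Z_{\le0}$. In particular,*
$$\mu-\lambda\notin\mathbb Z_{>0}\beta+K .$$

*Proof.* We have $E_\beta V_\lambda=0$ and $F_\beta V_\mu=0$. By Lemma 1(b), both operators are locally nilpotent. So $\lambda(h_\beta)$ is the highest weight, and $\mu(h_\beta)$ the lowest weight, of a finite-dimensional $\mathfrak{sl}_2$-module. The last claim follows from $\beta(h_\beta)>0$ and $K(h_\beta)=0$. ∎

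## 3. The support along the cosets of $K$

**Proposition 4.** *If $V$ is not induced, then $S+K$ is invariant under translation by $L$.*

*Proof.* Let $\bar S$ be the image of $S$ in $\mathfrak h^*/K$. Let $I$ be the finite set of classes $a\in Q/K$ for which $\mathfrak g[a]$ is injective. Then $\bar S+I\subset\bar S$.

Suppose a nonzero homomorphism $f:Q/K\to\mathbb Z$ is nonpositive on $I$. Then $\mathfrak n_f$ is a finite sum of spaces $\mathfrak g[a]$ with $f(a)>0$. Each such $a$ has infinite order and lies outside $I$, so $\mathfrak g[a]$ is nil by Lemma 1(b). Order these spaces by increasing $f(a)$. Lemma 2, with $\mathfrak i=0$, shows that $V$ is induced.

So no such $f$ exists. By Farkas' lemma, $I$ generates $\mathbb Q\otimes(Q/K)$ as a cone. Hence for each $\beta\in\Phi$ there is $m\ge1$ such that the class of $m\beta$ is a sum of elements of $I$. Thus $\bar S+m\beta\subset\bar S$.

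Suppose $\bar\lambda\in\bar S$ and $\bar\lambda+\beta\notin\bar S$. There is a least $j\ge2$ with $\bar\lambda+j\beta\in\bar S$. Lift $\bar\lambda$ and $\bar\lambda+j\beta$ to $\lambda,\mu\in S$. Then $\lambda+\beta\notin S$, $\mu-\beta\notin S$ and $\mu-\lambda\in j\beta+K$, contradicting Lemma 3. ∎

Let $\varphi:K\to\mathbb R$ be a nonzero homomorphism. A *$\varphi$-cut* is a nonempty proper subset $A$ of a coset of $K$ such that $A+\kappa\subset A$ whenever $\varphi(\kappa)<0$.

A $\varphi$-cut is bounded above: if $b$ is a point of the coset outside $A$, then $\varphi(a-b)\le0$ for all $a\in A$. It also determines $\varphi$ up to a positive factor. Indeed, if $\varphi'\neq0$ is not a positive multiple of $\varphi$, some $\kappa\in K$ satisfies $\varphi'(\kappa)<0<\varphi(\kappa)$. A $\varphi'$-cut is stable under adding $\kappa$, so it is not bounded above for $\varphi$.

**Lemma 5.** *Let $A,B$ be nonempty proper subsets of $K$. Suppose that for each $\kappa\in K$, either $A+\kappa\subset B$ or $B\subset A+\kappa$. Then $A$ and $B$ are $\varphi$-cuts for a common $\varphi$.*

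*Proof.* Put $X=\{\kappa:A+\kappa\subset B\}$. If $X=K$, then $B\supset A+K=K$. If $X=\emptyset$, then $B\subset\bigcap_\kappa(A+\kappa)=\emptyset$. So $X$ is nonempty and proper, and the monoid $\Gamma=\{\kappa:X+\kappa\subset X\}$ is not all of $K$.

Let $\kappa\notin\Gamma$. Then $\kappa=y-x$ with $x\in X$ and $y\notin X$, so
$$A+x\subset B\subset A+y .$$
This gives $A-\kappa\subset A$ and $B-\kappa\subset A+x\subset B$. The first inclusion implies $X-\kappa\subset X$. Thus
$$\kappa\notin\Gamma\ \Longrightarrow\ -\kappa\in\Gamma,\quad A-\kappa\subset A,\quad B-\kappa\subset B. \tag{1}$$

If $\kappa\notin\Gamma$, no positive multiple $m\kappa$ lies in $\Gamma$, since otherwise $\kappa=m\kappa+(m-1)(-\kappa)\in\Gamma$. So the convex cone generated by $\Gamma$ is not all of $\mathbb R\otimes K$. Hence some nonzero $\varphi:K\to\mathbb R$ is nonpositive on $\Gamma$. If $\varphi(\kappa)<0$, then $-\kappa\notin\Gamma$, and (1) gives $A+\kappa\subset A$ and $B+\kappa\subset B$. ∎

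**Proposition 6.** *Suppose $V$ is not induced, and let $\Lambda$ be a coset of $L$ that meets $S$ but is not contained in $S$. Then there is a nonzero $\varphi:K\to\mathbb R$ such that $S_\ell:=S\cap\ell$ is a $\varphi$-cut for every $K$-coset $\ell\subset\Lambda$.*

*Proof.* Every $S_\ell$ is nonempty, by Proposition 4.

*Every $S_\ell$ is proper.* At least one is proper, and $\Phi=-\Phi$ generates $L$. So it suffices to show that $S_\ell\ne\ell$ implies $S_{\ell+\beta}\ne\ell+\beta$ for $\beta\in\Phi$. Suppose instead that $\nu\in\ell\setminus S$ and $\ell+\beta\subset S$. Choose $\lambda\in S_{\ell-\beta}$, and put
$$\alpha=\nu-\lambda\in\beta+K\subset\Phi,\qquad \mu=\nu+\alpha\in S .$$
Then $\lambda+\alpha=\mu-\alpha=\nu\notin S$ and $\mu-\lambda=2\alpha$. This contradicts Lemma 3.

*Adjacent sets have comparable translates.* Let $\beta\in\Phi$ and $\alpha\in\beta+K$. Suppose neither of $S_\ell+\alpha$ and $S_{\ell+\beta}$ contains the other. Then there are $\lambda\in S_\ell$ and $\mu\in S_{\ell+\beta}$ with $\lambda+\alpha\notin S$ and $\mu-\alpha\notin S$. Since $\mu-\lambda\in\alpha+K$, this again contradicts Lemma 3.

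By Lemma 5, $S_\ell$ and $S_{\ell+\beta}$ are cuts for a common functional. A cut determines its functional up to a positive factor, so one $\varphi$ serves for all $\ell\subset\Lambda$. ∎

The group $\varphi(K)$ is either cyclic or dense in $\mathbb R$. We treat the cyclic case now and the dense case in Section 7. Put $K_0=\ker\varphi$. For affine algebras and superalgebras $K_0=0$, so the spaces $\mathfrak g[b]$ below are single root spaces.

**Proposition 7.** *In the situation of Proposition 6, suppose $\varphi(K)$ is cyclic. Then there is a homomorphism $f:Q\to\mathbb Z$, with $f|_K$ a positive multiple of $\varphi$, such that every weight vector $v\in V[\Lambda]$ has the following properties.*

*(a) There is $N>0$ such that $\mathfrak g_\gamma v=0$ for all $\gamma\in L$ with $f(\gamma)>N$.*

*(b) For each $b\in L/K_0$ with $f(b)>0$, some power of $\mathfrak g[b]$ kills $v$.*

*Proof.* Let $\eta$ be the generator of $K/K_0$ with $\varphi(\eta)>0$. Call a coset of $\mathbb Z\eta$ in $\mathfrak h^*/K_0$ a *line*, ordered in the direction of $\eta$. Let $T$ be the image of $S\cap\Lambda$ in $\mathfrak h^*/K_0$. By Proposition 6, $T-\eta\subset T$, and $T$ is bounded above on each line. The roots lie on finitely many lines.

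Let $J$ be the set of $b\in L/K_0$ for which $\mathfrak g[b]$ is injective. Since $T+J\subset T$, the set $J$ is bounded above on each line. Let $J_0$ consist of the top element of $J$ on each line that meets $J$. This is a finite set.

Suppose $\eta$ lay in the cone generated by $J_0$ in $\mathbb Q\otimes(Q/K_0)$. Then some $m\eta$ with $m>0$ would be a sum of elements of $J_0$. This would give $T+m\eta\subset T$, which is impossible. By Farkas' lemma there is $f:Q/K_0\to\mathbb Z$ with $f(\eta)>0$ and $f\le0$ on $J_0$. Hence $f\le0$ on $J$.

Part (a) holds because the roots lie on finitely many lines and $T$ is bounded above on each line.

For (b), note that $b\notin J$. If $b$ has infinite order modulo $K$, then $\mathfrak g[b]$ is nil by Lemma 1(b). Otherwise $mb=n\eta$ with $m,n>0$. Then $\mathfrak g[b]^{mk}v=0$ for large $k$, again because $T$ is bounded above on each line. ∎

**Corollary 8.** *Suppose $L=Q$ and $V$ is neither dense nor induced. Then Proposition 6 applies to the $Q$-coset containing $S$, and $\varphi(K)$ is dense in $\mathbb R$.*

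*Proof.* Suppose $\varphi(K)$ is cyclic. Take a nonzero weight vector $v$, and take $f$ and $N$ from Proposition 7. Apply Lemma 2 to $\mathfrak n_f$ with $\mathfrak i=\bigoplus_{f(\gamma)>N}\mathfrak g_\gamma$. For the $\mathfrak m_j$, take the finitely many nonzero spaces $\mathfrak g[b]$ with $b\in Q/K_0$ and $0<f(b)\le N$, ordered by increasing $f(b)$. The lemma shows that $V$ is induced, a contradiction. ∎

## 4. Affine Lie algebras

**Proof of Theorem A for Lie algebras.** Here $L=Q$ and $K=\mathbb Zr\delta$ is cyclic. By Corollary 8, $V$ is dense or induced. ∎

**Proof of Theorem B.** If $V$ is induced, pass to its top layer, a simple module over $\mathfrak l_{f_1}$. If that module is induced, repeat. The rank of the root lattice drops at each step, so the process stops.

Extend positive multiples of the functionals $f_1,\dots,f_k$ so obtained to $Q$. The lexicographic sign of $(f_1,\dots,f_k)$ defines a parabolic subalgebra $\mathfrak p=\mathfrak l\oplus\mathfrak n$. The last top layer is a simple $\mathfrak l$-module $\Omega\subset V$ that is killed by $\mathfrak n$ and is not induced. So $V$ is the simple quotient of $U(\mathfrak g)\otimes_{U(\mathfrak p)}\Omega$.

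Let $\Phi$ be the set of real roots of $\mathfrak l$, and put $L=\mathbb Z\Phi$. We must show that $\operatorname{supp}\Omega$ is $L$-invariant, and we may assume $\Phi\ne\emptyset$. If $\delta$ is not a root of $\mathfrak l$, then $\mathfrak l$ is finite-dimensional and satisfies (H1) and (H2) with $K=0$. No nonzero $\varphi$ exists, so the claim follows from Proposition 6.

Otherwise take $K=\mathbb Zr\delta$, and suppose the claim fails. Propositions 6 and 7, applied to $\mathfrak l$ and $\Omega$, give $\Lambda$, $f$, a nonzero $v\in\Omega_\lambda$ with $\lambda\in\Lambda$, and $N$. Replacing $\delta$ by $-\delta$ if necessary, assume $f(\delta)>0$. Write $L\cap\mathbb Z\delta=m\mathbb Z\delta$.

The roots of $\mathfrak l$ outside $L$ are the $j\delta$ with $m\nmid j$. For such $j$ and for $\beta\in\Phi$, the sum $\beta+j\delta$ is not a root, since otherwise $j\delta\in L$. Hence the spaces
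$$\mathfrak z_i=\bigoplus_{j>0,\ j\equiv i\ (\mathrm{mod}\ m)}\mathfrak g_{j\delta}\qquad(0<i<m)$$
are central in the subalgebra $\mathfrak n_f$ of $\mathfrak l$. The support is bounded above on $\lambda+m\mathbb Z\delta$, which is a finite union of $K$-cosets in $\Lambda$. So $\mathfrak z_i^{mn}v=0$ for large $n$.

Apply Lemma 2 with $\mathfrak i=\bigoplus_{\gamma\in L,\ f(\gamma)>N}\mathfrak l_\gamma$. For the $\mathfrak m_j$, take the root spaces $\mathfrak l_\gamma$ with $\gamma\in L$ and $0<f(\gamma)\le N$ in increasing order, followed by the $\mathfrak z_i$. This shows that $\Omega$ is induced, a contradiction. ∎

## 5. Affine Lie superalgebras

We use the standard structure theory [K1, vdL]; the twisted root systems are tabulated in [Y2]. A symmetrizable affine Lie superalgebra is obtained from a loop superalgebra $\bigoplus_n\mathfrak s^{[n]}\otimes t^n$ by adjoining central elements and derivations, all lying in $\mathfrak h$. Here $\mathfrak s$ is basic classical simple, and the $\mathfrak s^{[n]}$ are the eigenspaces of an automorphism $\sigma$ of order $r$. In type $A(n,n)^{(1)}$, as in the Kac–Moody construction, $\mathfrak h$ contains the derivation defining the grading $\mathfrak s=\mathfrak s_{-1}\oplus\mathfrak s_0\oplus\mathfrak s_1$.

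Let $\Phi$ be the set of real, that is, non-isotropic, roots, and let $K=\mathbb Zr\delta$. An even real root gives a copy of $\mathfrak{sl}_2$, and an odd one gives a copy of $\mathfrak{osp}(1|2)$. So (H1) and (H2) hold. The root systems fall into three cases.

| Case | Types | $Q/L$ |
|---|---|---|
| 0 | $B(m,n)^{(1)}$, $G(3)^{(1)}$, $A(2k,2l-1)^{(2)}$, $A(2k,2l)^{(4)}$, $D(k+1,l)^{(2)}$, with $k=0$ allowed | $0$ |
| I | $A(m,n)^{(1)}$, $C(n)^{(1)}$ | $\mathbb Z$ |
| II | $D(m,n)^{(1)}$ with $m\ge2$, $D(2,1;a)^{(1)}$, $F(4)^{(1)}$, $A(2k-1,2l-1)^{(2)}$ with $(k,l)\ne(1,1)$ | $\mathbb Z/2$ |

In Case 0, Theorem A follows from Corollary 8.

In Cases I and II, grade $\mathfrak g$ by $Q/L$. The part of degree zero is $\mathfrak g_{\bar0}$. Let $\mathfrak u^\pm$ be the part of degree $\pm1$. In Case I, $\mathfrak u^\pm$ is the loop space of $\mathfrak w^\pm=\mathfrak s_{\pm1}$. In Case II, $\mathfrak u^+=\mathfrak u^-=\mathfrak g_{\bar1}$ is the loop space of $\mathfrak w^\pm=\mathfrak s_{\bar1}$. We use two facts.

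**(F1)** Twice an odd root is not a root. So $x^2=0$ in $U(\mathfrak g)$ for each odd root vector $x$, and some power of each odd root space is zero.

**(F2)** The $\mathfrak s_{\bar0}$-module $\mathfrak w^\pm$ has dimension greater than one and no nonzero proper $\sigma$-stable submodule.

In the untwisted types, (F2) holds because $\mathfrak w^\pm$ is simple. In type $A(2k-1,2l-1)^{(2)}$, it is the sum of two non-isomorphic simple modules interchanged by $\sigma$.

**Proof of Theorem A in Cases I and II.** Suppose $V$ is not induced. Then $\mathfrak u^+$ and $\mathfrak u^-$ are injective. In Case I this is because each has the form $\mathfrak n_f$. In Case II it is because $[\mathfrak s_{\bar1},\mathfrak s_{\bar1}]=\mathfrak s_{\bar0}$, so the subalgebra generated by $\mathfrak g_{\bar1}$ contains every $\mathfrak n_f$. Consequently $S$ meets every $L$-coset in its $Q$-coset.

Suppose $V$ is not dense. Then Propositions 6 and 7 apply to some $L$-coset $\Lambda$ and give a functional $f$. Replacing $t$ by $t^{-1}$ if necessary, assume $f(\delta)>0$. Grade $V=\bigoplus_{j\in Q/L}V^j$ so that $V^0=V[\Lambda]$.

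Say that an $\mathfrak h$-stable subspace of $\mathfrak g$ *eventually kills* $v$ if its components of weight $\gamma$ kill $v$ whenever $f(\gamma)$ is large enough. Equivalently, its components of large enough $t$-degree kill $v$. By Proposition 7(a), $\mathfrak g_{\bar0}$ eventually kills every vector of $V^0$.

*Step 1. If $v\in V^0$ is killed by a nonzero root vector $x\in\mathfrak u^\pm$, then $\mathfrak u^\pm$ eventually kills $v$.*

Write $x=y\otimes t^p$. By (F2), $\mathfrak w^\pm$ is spanned by finitely many elements
$$w=[z_1,[z_2,\dots,[z_q,y]\dots]],\qquad q\ge1,$$
where the $z_i\in\mathfrak s_{\bar0}$ are eigenvectors of $\sigma$. The annihilator of $v$ is a subalgebra. It contains $x$, and it contains each $z_i\otimes t^n\in\mathfrak g$ with $n$ large. Hence it contains $w\otimes t^n$ for all large $n$ in the residue class modulo $r$ determined by $w$. This proves Step 1.

*Step 2. Some nonzero weight vector of $V^0$ is eventually killed by $\mathfrak g$.*

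Consider the $\mathfrak g_{\bar0}$-submodules $W^+=\mathfrak u^+V^{-1}$ and $W^-=\mathfrak u^-V^{1}$ of $V^0$. The space $W^\pm$ is spanned by vectors $xu$ with $x\in\mathfrak u^\pm$ a root vector, and $x$ kills $xu$ by (F1). By Step 1, $\mathfrak u^\pm$ eventually kills every vector of $W^\pm$.

Since $\mathfrak u^+$ and $\mathfrak u^-$ are injective, there are a nonzero weight vector $w\in W^+$ and root vectors $x\in\mathfrak u^+$, $x'\in\mathfrak u^-$ with $v:=x'xw\ne0$. Clearly $v\in W^-$. Also
$$v=[x',x]w-x(x'w)\in W^+ .$$
So $\mathfrak g_{\bar0}$, $\mathfrak u^+$ and $\mathfrak u^-$ all eventually kill $v$.

*Step 3.* Choose $N>0$ such that $\mathfrak i=\bigoplus_{f(\gamma)>N}\mathfrak g_\gamma$ kills $v$. Each of the finitely many root spaces with $0<f(\gamma)\le N$ has a power that kills $v$. This follows from Proposition 7(b) for even roots and from (F1) for odd roots. By Lemma 2, $V$ is induced, a contradiction. ∎

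## 6. Proof of Theorem C

By Theorem A, $V$ is dense. Let $\mu\in S$ with $\dim V_\mu<\infty$.

Let $\beta$ be an even real root with triple $(E,h,F)$, and put $z=\mu(h)$. Suppose $E$ is not injective, so that it is locally nilpotent. Every $V_{\mu+n\beta}$ is nonzero. Hence for infinitely many $n>0$ there is a nonzero $v_n\in V_{\mu+n\beta}$ with $Ev_n=0$. We have
$$E^nF^nv_n=n!\prod_{j=0}^{n-1}(z+2n-j)\,v_n ,$$
so $F^nv_n\in V_\mu$ is nonzero for large $n$. The Casimir element $4FE+h^2+2h$ acts on this vector by $(z+2n)(z+2n+2)$. It therefore has infinitely many eigenvalues on $V_\mu$, which is impossible.

So all even real root vectors are injective. Odd real root vectors are injective too, since their squares are nonzero even real root vectors. Hence the multiplicity is constant on $\mu+L$. For Lie algebras, $\mu+L=S$.

Finally, choose $H$ in the Cartan subalgebra of $\mathfrak s^{[0]}$ with $(H,H)\ne0$, using the loop realization also in the Lie algebra case. If the level is nonzero, the elements $H\otimes t^{\pm r}$ and $H\otimes t^{\pm2r}$ define an action of the second Weyl algebra on $\bigoplus_nV_{\mu+nr\delta}$. These weight spaces have constant finite dimension, so a nonzero weight vector generates a module of at most linear growth. This contradicts Bernstein's inequality, which says that a nonzero module over the second Weyl algebra has Gelfand–Kirillov dimension at least $2$. ∎

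## 7. Proof of Theorem D

By a toroidal Lie algebra we mean the universal central extension of $\mathfrak s\otimes\mathbb C[t_1^{\pm1},\dots,t_n^{\pm1}]$, where $\mathfrak s$ is a finite-dimensional simple Lie algebra, with the $n$ degree derivations adjoined. Extended affine Lie algebras are as in [AABGP].

In both cases let $\Phi$ be the set of non-isotropic roots, and let $Q^0$ be the lattice spanned by the isotropic roots. There is a symmetric bilinear form on $\mathfrak h^*$ with
$$(Q^0,Q)=0,\qquad \nu(h_\beta)=\frac{2(\nu,\beta)}{(\beta,\beta)}\quad(\beta\in\Phi).$$
The structure theorem for extended affine root systems [AABGP, Chapter II, §2] shows that $\Delta$ is finite modulo $Q^0$, that $\Phi+12Q^0=\Phi$, and that $\mathbb Z\Phi=Q$. For toroidal algebras these facts are immediate. So (H1) and (H2) hold with $K=12Q^0$, and $L=Q$.

Suppose $V$ is neither dense nor induced, and fix $\lambda_0\in S$. By Corollary 8, the sets $S_\ell$, for $K$-cosets $\ell\subset\lambda_0+Q$, are $\varphi$-cuts, with $\varphi(K)$ dense in $\mathbb R$. Extend $\varphi$ to $Q$ and put
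$$\tau(\ell)=\sup\{\varphi(\nu-\lambda_0):\nu\in S_\ell\}\in\mathbb R .$$
By the definition of a cut,
$$\{\nu\in\ell:\varphi(\nu-\lambda_0)<\tau(\ell)\}\subset S_\ell\subset\{\nu\in\ell:\varphi(\nu-\lambda_0)\le\tau(\ell)\}. \tag{2}$$

We claim that for $\beta\in\Phi$ the difference $\tau(\ell+\beta)-\tau(\ell)$ does not depend on $\ell$. Suppose that
$$p=\tau(\ell+\beta)-\tau(\ell)<q=\tau(\ell'+\beta)-\tau(\ell').$$
The set $\Sigma=\{\alpha\in\beta+K:p<\varphi(\alpha)<q\}$ is nonempty, because $\varphi(K)$ is dense.

Let $\alpha\in\Sigma$. Choosing $\lambda\in S_\ell$ and $\mu\in S_{\ell'+\beta}$ close enough to the suprema, we get $\lambda+\alpha\notin S$ and $\mu-\alpha\notin S$. By Lemma 3, $E_\alpha$ and $F_\alpha$ are locally nilpotent, so the reflection $s_\alpha$ preserves $S$. The same lemma gives
$$n(\alpha):=\frac{2(\lambda,\alpha)}{(\beta,\beta)}\in\mathbb Z_{\ge0}.$$
This number does not depend on the choice of $\lambda\in\ell$.

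Choose $\alpha\in\Sigma$ minimizing $n(\alpha)$. By density there is $\kappa\in K$ with $\varphi(\kappa)\ne0$ and $\alpha\pm\kappa\in\Sigma$. Minimality forces $(\lambda,\kappa)=0$. Hence $(\nu,\kappa)=0$ for all $\nu\in\lambda_0+Q$, and
$$s_\alpha s_{\alpha+\kappa}(\nu)=\nu-\nu(h_\alpha)\kappa .$$
Since $S$ meets every $K$-coset in $\lambda_0+Q$, some $\nu\in S$ has $\nu(h_\alpha)\ne0$. Then $S\supset\nu+\mathbb Z\,\nu(h_\alpha)\kappa$, which contradicts (2). This proves the claim.

As $\Phi$ generates $Q$, the formula $g(\gamma)=\tau(\ell+\gamma)-\tau(\ell)$ defines a homomorphism $g:Q\to\mathbb R$ that vanishes on $K$. Now (2) is the assertion of Theorem D, with $f=\varphi-g$ and $a=\tau(\lambda_0+K)$. ∎

**The third alternative occurs whenever $Q^0$ has rank at least two.** Take an injective homomorphism $f:Q\to\mathbb R$, and take $\lambda$ with $\lambda(h_\beta)\notin\mathbb Z$ for all $\beta\in\Phi$. Let $V$ be the simple module of highest weight $\lambda$ for the order defined by $f$. It is not dense, and its support contains $\lambda+\mathbb Z_{\ge0}\beta$ for every $\beta\in\Phi$ with $f(\beta)<0$.

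Suppose $f':Q\to\mathbb Z$ is bounded above on $S-\lambda$. Then $f'\le0$ on all these roots. Applying this to $\beta+n\kappa$ with $n$ large shows that $f'(\kappa)\le0$ whenever $\kappa\in K$ and $f(\kappa)<0$. So $f'|_K$ is a multiple of $f|_K$, and it is zero because $f(K)$ is dense. Each $K$-coset in $\Phi$ contains a root with $f<0$. Hence $f'\le0$ on $\Phi=-\Phi$, and $f'=0$. Thus $V$ is not induced.
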